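\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bJ}{\mathbb{J}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sL}{\mathscr{L}}
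\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ev}{Ev}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spe}{sp}

\title{Trivial zeros of finite slope $p$-adic $L$-functions for $\GL_{2n}$ with Shalika models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Greenberg--Benois trivial zero conjecture at the central point for regular non-critical refinements of cuspidal automorphic representations of symplectic type on $\GL_{2n}$ over totally real fields, provided that each prime above $p$ contributes at most a simple zero. There is no ordinarity assumption, any number of primes may contribute, and the ramification at $p$ and away from $p$ is arbitrary. The local ingredient is a pair of improved Friedberg--Jacquet functionals at each exceptional prime, obtained from Godement--Jacquet theory and the Bernstein centre. The global ingredient is a parity argument which produces an \'etale $p$-adic family through the refinement, with no hypothesis of regular weight or of non-vanishing of $L$-values.
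\end{abstract}

\maketitle

\section*{Introduction}

A $p$-adic $L$-function can vanish at a critical point simply because its interpolation factor does. Mazur--Tate--Teitelbaum \cite{MTT} predicted for elliptic curves that the complex $L$-value then reappears in the derivative, multiplied by an $\sL$-invariant. Greenberg \cite{Gr} extended the prediction to ordinary motives, and Benois \cite{Ben} to non-ordinary ones. For $\GL_2$ the central case was proved by Greenberg--Stevens \cite{GS} in weight two over $\Q$. Over totally real fields it is due to Spie{\ss} \cite{Sp} in parallel weight two, and to Barrera--Dimitrov--Jorza \cite{BDJ} for non-critical refinements of any weight.

We consider regular algebraic cuspidal automorphic representations $\pi$ of $\GL_{2n}$ over a totally real field $F$ which have a Shalika model (RASCARs). Their $p$-adic $L$-functions were constructed in the ordinary case in \cite{AG,Geh,DJR,LS}, and in finite slope for $\pi$ spherical at $p$ in \cite{BDW}. A central trivial zero requires ramification at $p$. Dimitrov--Jorza \cite{DJ} carried the construction to parahoric level, with the Greenberg--Benois conjecture as the intended application. In this paper we construct the $p$-adic $L$-function for arbitrary ramification and prove the conjectured formula.

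If the centre is a critical point, we may twist by an integral power of $|\det|$ and assume that $\pi$ is unitary. A refinement $\widetilde\pi$ selects one half $\sigma_\fp^+$ of the Langlands parameter of $\pi_\fp$ for each $\fp\mid p$. The interpolation factor at $\fp$ is
\begin{equation}\label{eq:e}
e_\fp(\chi,z)=\gamma\big(z+\tfrac12,\sigma_\fp^+\otimes\chi_\fp,\psi_\fp^{-1}\big)^{-1}L\big(z+\tfrac12,\pi_\fp\otimes\chi_\fp\big)^{-1},\qquad e_\fp(z)=e_\fp(\mathbf 1,z).
\end{equation}
Let $E$ be the set of \emph{exceptional} primes, those with $e_\fp(0)=0$. The vanishing factor is $1-q_\fp^z$. We put $e_\fp^*=\lim_{z\to0}e_\fp(z)/(1-q_\fp^z)$ for $\fp\in E$, and $e_\fp^*=e_\fp(0)$ otherwise. We write $L_p(\widetilde\pi,s)$ for the cyclotomic $p$-adic $L$-function, centred at $s=0$, and $\Omega_{\widetilde\pi}$ for the period in its interpolation formula at the centre.

\begin{theorem}\label{t:main}
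Let $\pi$ be a unitary RASCAR of $\GL_{2n}$ over a totally real field, and let $\widetilde\pi$ be a regular non-critical refinement (Definitions \ref{d:ref} and \ref{d:nc}), for instance a regular refinement of non-critical slope. Suppose that the zero of $e_\fp(z)$ at $z=0$ is simple for each $\fp\in E$, and put $r=|E|$. Then $L_p(\widetilde\pi,s)$ vanishes to order at least $r$ at $s=0$, and
\[
\frac{1}{r!}L_p^{(r)}(\widetilde\pi,0)=\prod_{\fp\in E}\sL_\fp\cdot\prod_{\fp\mid p}e_\fp^*\cdot\frac{L(\pi,\frac12)}{\Omega_{\widetilde\pi}},
\]
where $\sL_\fp$ is the Fontaine--Mazur invariant at $\fp$ of the Galois representation of $\pi$ (Definition \ref{d:L}).
\end{theorem}

The local zeros are simple whenever the cuspidal support of each $\pi_\fp$ is multiplicity free, as it is throughout \cite{DJ}. The theorem makes no assumption on $p$, on the image or irreducibility of the Galois representation, or on $L(\pi,\frac12)$. It also applies to finite order twists of $\pi$, which need not be self-dual.

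The higher rank exceptional zero formulas of Liu--Rosso \cite{LR} and Barrera--Graham--Williams \cite{BGW} concern ordinary representations of odd rank. The introduction of \cite{BGW} records that no case was known in symplectic type with $n\geqslant2$, and \cite{BGW2} describes the obstacles to extending automorphic $\sL$-invariants beyond the ordinary case. Ordinarity is a severe restriction here. \emph{If $\pi$ has more than one critical point, then no exceptional prime is ordinary} (see \S\ref{ss:tate}).

For an example, let $f$ be a newform of even weight $\kappa\geqslant4$ and trivial character which is Steinberg at $p$. Let $g$ be a non-CM newform of weight $>\kappa$ which is ordinary and unramified at $p$. The Kim--Shahidi product $\pi=f\boxtimes\operatorname{Ad}(g)$ on $\GL_6$ has a regular refinement of slope $\frac\kappa2-1$, given by its three Frobenius eigenvalues of smallest valuation. This slope is positive and non-critical. Theorem \ref{t:main} applies with $r=1$, and $\sL_p$ is the $\sL$-invariant of $f$.

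Let us describe the proof. We deform $\widetilde\pi$ over a polydisc with one weight variable $k_\fp$ for each $\fp\mid p$, and obtain a function $\bL(k,s)$. In \cite{BDW,DJ} the existence of the family is deduced from non-vanishing of $L$-values. We deduce it from the fact that the involution $g\mapsto{}^tg^{-1}$ acts with opposite signs on cuspidal cohomology in adjacent degrees (Theorem \ref{t:family}). This involution was used by Xiang \cite{Xi} to construct self-dual families through the twisted trace formula.

Next, for each $\fp\in E$ we remove an Euler factor from $\bL$ on \emph{both} hyperplanes $s=\pm k_\fp$. The two improvements come from two affine charts of the Grassmannian, and the sign can be chosen independently at each prime. Improved $p$-adic $L$-functions go back to \cite{GS}, and partially improved ones to \cite{BDJ}. A Colmez--Greenberg--Stevens formula shows that the linear terms of the two Euler factors differ by $2\sL_\fp k_\fp$. Since a form of degree at most $r$ is determined by its restrictions to $2r$ hyperplanes, induction gives the whole leading term of $\bL(k,s)$. The argument uses no functional equation and no root numbers.

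\begin{remark}
We do not treat critical or irregular refinements, or trivial zeros at near-central points. Nor do we treat a multiple zero at a single prime, as for $\pi_\fp=\St_2\times\St_2$, where Benois's invariant is the determinant of a matrix.
\end{remark}

\subsection*{Conventions}
We fix $\C\cong\overline\Q_p$ and a finite extension $L/\Q_p$, enlarged when necessary. Uniformizers correspond to geometric Frobenius elements, and $\log_pp=0$. On a $p$-adic field, $\Nm$ is the norm to $\Q_p$ and $\unr(a)$ is the unramified character sending uniformizers to $a$. Thus $\chi_\cyc=\Nm(\cdot)|\cdot|$, and the Hodge filtration of $\chi_\cyc$ jumps at $-1$.

\section{Regular refinements and their $\sL$-invariants}\label{s1}

In this section and the next, $F$ is a finite extension of $\Q_p$, with integers $\cO$, uniformizer $\varpi$, valuation $\ord$ and residue cardinality $q$. Let $G=\GL_{2n}(F)$ and $G_n=\GL_n(F)$. Let $Q=HU$ and $\overline Q=H\overline U$ be the upper and lower parabolic subgroups with Levi $H=G_n\times G_n$. We fix a finite order character $\eta$ of $F^\times$ and an irreducible tempered representation $\pi$ of $G$, with Weil--Deligne parameter $\rho=\rec(\pi)$.

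\subsection{Refinements}

\begin{definition}\label{d:ref}
A \emph{refinement} of $\pi$ is an $n$-dimensional Weil--Deligne subrepresentation $\rho^+\subset\rho$ such that $\rho^-=\rho/\rho^+$ is isomorphic to $(\rho^+)^\vee\otimes\eta$. It is \emph{regular} if $\det\rho^+$ occurs exactly once in the Weil group representation $\wedge^n\rho$. We define $\sigma^\pm$ by $\rec(\sigma^\pm)=\rho^\pm$.
\end{definition}

For parahoric refinements, these are the conditions of \cite{DJ} that the refinement be spin and that its Hecke eigenvalue be simple. We fix a regular refinement and define $e(\chi,z)$, $e(z)$ and $e^*$ as in the introduction.

\begin{lemma}\label{l:reg}
\begin{enumerate}
\item The Weil group representations $\rho^+$ and $\rho^-$ have no common constituent. No Weil subrepresentation $\mu\subset\rho^+$ of dimension $2i>0$ has determinant $\eta^i$.
\item In the normalized Jacquet module of $\pi$ along $Q$, the generalized $\det\rho^+$-eigenspace for the centre of $G_n\times1$ is $\sigma^+\boxtimes\sigma^-$.
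\item Suppose that $e(z)$ has a simple zero at $z=0$. Then $|\cdot|^{1/2}$ and $|\cdot|^{-1/2}$ each occur once in $\rho$, the first in $\rho^+$ and the second in $\rho^-$, and the monodromy operator $N$ maps the second onto the first.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose non-zero Weil subrepresentations $\mu^\pm\subset\rho^\pm$ have the same dimension and determinant. Exchanging them gives a second occurrence of $\det\rho^+$ in $\wedge^n\rho$, which is excluded. Apply this to a common constituent, and to the pair $\mu$, $\mu^\vee\otimes\eta$.

(2) Write $\pi=\prod_i\St(\Delta_i)$, where the $\Delta_i$ are segments with exponents $[-b_i,b_i]$ on unitary supercuspidals. By the geometric lemma and \cite[\S9]{Zel}, the Jacquet module has a filtration with graded pieces $\prod\St(\Delta_i')\boxtimes\prod\St(\Delta_i'')$. These are indexed by the ways of cutting each $\Delta_i$ into an upper part $\Delta'_i$ and a lower part $\Delta_i''$, with upper parts of total degree $n$. By (1), $\rho^+$ is a sum of isotypic components, so it comes from such a cut. By regularity no other cut has the same central character.

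Suppose two upper parts $[a_1,b_1]$ and $[a_2,b_2]$ of this cut are linked, with $a_1<a_2\leqslant b_1+1$ and $b_1<b_2$. Then the exponent $a_2-1$ belongs to both $\Delta_1'$ and $\Delta_2''$, contrary to (1). Symmetrically, no two lower parts are linked. Hence both products are irreducible, and their parameters are $\rho^\pm$.

(3) By temperedness, $L(z+\frac12,\pi)$ and $L(z+\frac12,\sigma^+)$ are finite at $z=0$. The order of $e(z)$ is therefore the order of the pole of $L(\frac12-z,(\sigma^+)^\vee)$, which is the multiplicity of $|\cdot|^{1/2}$ in $\rho^+/N\rho^+$. By temperedness again, $N$ maps the $|\cdot|^{-1/2}$-isotypic part of $\rho$ isomorphically onto the $|\cdot|^{1/2}$-isotypic part. By (1), each of these lies in $\rho^+$ or meets it trivially. The claim follows.
\end{proof}

\subsection{The Tate period}\label{ss:tate}

Let $V$ be a de Rham representation of $\Gal_F$ over $L$ whose Frobenius semisimplified Weil--Deligne representation is $\rho\otimes|\cdot|^{1/2}$, and such that $\Fil^0D_{\mathrm{dR}}(V)$ has rank $n$ at every embedding. By Lemma \ref{l:reg}(1), $\rho^+$ determines a submodule $D\subset D_{\mathrm{pst}}(V)$. We call $D$ \emph{transverse} if it meets $\Fil^0$ trivially after extension of scalars. This is the condition of Perrin-Riou under which Benois's conjecture is stated.

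Let $\cR$ be the Robba ring and $\bD=\bD(V)$ the $(\varphi,\Gamma)$-module of $V$. By \cite{Ber}, de Rham $(\varphi,\Gamma)$-modules are equivalent to filtered $(\varphi,N,\Gal_F)$-modules. So $D$ gives an exact sequence
\begin{equation}\label{eq:ext}
0\to\bD^+\to\bD\to\bD^-\to0 .
\end{equation}
For the rest of this section, assume that $D$ is transverse and that $e(z)$ has a simple zero at $0$. The filtration jumps of $\bD^+$ are then $\leqslant-1$, and those of $\bD^-$ are $\geqslant0$. Consequently the spaces
\begin{equation}\label{eq:lines}
\Hom(\bD^+,\cR(\chi_\cyc))\quad\text{and}\quad\Hom(\cR,\bD^-)
\end{equation}
can be computed on Weil--Deligne representations. By Lemma \ref{l:reg}(3) they are lines. Pushing out and pulling back \eqref{eq:ext} along generators gives a class
\[
\bq\in\rH^1(\cR(\chi_\cyc))=F^\times\widehat\otimes L,
\]
well defined up to $L^\times$. The corresponding extension has $N\neq0$, so $\ord\bq\ne0$.

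\begin{definition}\label{d:L}
We put $\sL=\log_p(\Nm\bq)/\ord\bq$.
\end{definition}

This is the Fontaine--Mazur invariant of the rank two subquotient of $D_{\mathrm{pst}}(V)$ with Frobenius eigenvalues $q^{-1}$ and $1$. For semistable $V$ that subquotient is Benois's exceptional subquotient. As it has non-zero monodromy, his global invariant is, whenever defined, the product of these local ones; compare \cite{Ben}, \cite{Ro} and \cite[\S6]{BDJ}. Conventions on signs and residue degrees vary. Ours is fixed by the case of a Tate curve, for which $\bq$ is the Tate period.

If the refinement is ordinary, then $\bD^+$ is \'etale. It comes from a subrepresentation of $V$ with quotient $L(1)$, so $-1$ is a filtration jump at every embedding. For the representations of \S\ref{s3} this forces the centre to be the only critical point.

\subsection{Variation in a family}

The following is a version of the formula of Greenberg--Stevens and Colmez \cite{Col}. It needs only a submodule of rank $n$, and it allows a ramified base and a non-semisimple special fibre.

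\begin{proposition}\label{p:CGS}
Let $\mathcal B$ be a closed disc with coordinate $k$. Let $\delta,\delta^\pm:F^\times\to\cO(\mathcal B)^\times$ be continuous characters with $\cR(\delta_0)\cong\wedge^n\bD^+$, $\delta_0^+=\chi_\cyc$ and $\delta^-_0=\mathbf 1$. Let $C\to\mathcal B$ be a non-constant map from a smooth connected affinoid curve, and let $x_0\in C(L)$ lie above $0$. Let $\mathcal V$ be a family of representations of $\Gal_F$ over $C$ such that $\mathcal V_{x_0}$ has a filtration with $\gr\mathcal V_{x_0}=V$. Suppose that, for a set of points $x$ accumulating at $x_0$, the module $\bD_x=\bD(\mathcal V_x)$ has a saturated submodule $\bD_x^+$ of rank $n$ such that
\begin{enumerate}
\item[(a)] $\wedge^n\bD_x^+\cong\cR(\delta_x)$, and $\Hom(\cR(\delta_x),\wedge^n\bD_x)$ is a line;
\item[(b)] there are non-zero maps $\bD_x^+\to\cR(\delta_x^+)$ and $\cR(\delta_x^-)\to\bD_x/\bD_x^+$.
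\end{enumerate}
Write $\delta^+/\delta^-\equiv\chi_\cyc\cdot(1+k\xi)\pmod{k^2}$ with $\xi\in\Hom(F^\times,L)$. Then $\xi(\bq)=0$.
\end{proposition}

\begin{proof}
We use two results of \cite{KPX}. First, the cohomology of a $(\varphi,\Gamma)$-module over $C$ is a perfect complex compatible with base change \cite[\S4.4]{KPX}. Hence, if infinitely many fibres have non-zero invariants, there is an invariant section which does not vanish at $x_0$. Second, suppose that on a Zariski dense set of points the maps from $\cR(\delta_x)$ to the fibre form a line and have saturated image. Then these images glue to a saturated rank one submodule over a Zariski open set containing those points \cite[Thm.~6.3.9]{KPX}. No blow-up is needed on a smooth curve.

By regularity, every non-zero map $\cR(\delta_0)\to\wedge^n\bD$ is an isomorphism onto $\wedge^n\bD^+$. Since $\gr\wedge^n\bD_{x_0}=\wedge^n\bD$, the space $\Hom(\cR(\delta_0),\wedge^n\bD_{x_0})$ has dimension at most one, and its non-zero elements have saturated image. It is non-zero by the first result. We may therefore add $x_0$ to the dense set in the second. After shrinking $C$ we obtain a saturated line $\cR_C(\delta)\subset\wedge^n\bD_C$. The Pl\"ucker relations hold for it at a dense set of points, hence identically. So it is the determinant of a saturated submodule $\bD_C^+$ of rank $n$. Put $\bD_C^-=\bD_C/\bD_C^+$.

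By (b) there are maps $\iota^+:\bD_C^+\to\cR_C(\delta^+)$ and $\iota^-:\cR_C(\delta^-)\to\bD_C^-$ which do not vanish at $x_0$. Applied to the extension class of $\bD_C$, they give $c\in\rH^1(\cR_C(\delta^+/\delta^-))$.

We claim that $c(x_0)\in L^\times\bq$. For the induced filtration, $\gr\bD_{x_0}^+$ is a rank $n$ submodule of $\bD$ with determinant $\cR(\delta_0)$. Its top exterior power is then $\wedge^n\bD^+$, so it equals $\bD^+$. It follows that $\gr\bD^-_{x_0}=\bD^-$. Each line in \eqref{eq:lines} is supported on one graded piece, and the two pieces have the same index $i$ because $\bq\ne0$. Number the filtration increasingly. By d\'evissage, $\iota^-_{x_0}$ lands in step $i$, the map $\iota^+_{x_0}$ kills step $i-1$, and both induce non-zero maps on $\gr_i$. Thus $c(x_0)$ can be computed on $\gr_i$, which proves the claim.

Let $A=\cO_{C,x_0}/k\fm_{x_0}$, an algebra over $L[k]/k^2$. Choose an $L$-linear form $\ell$ on $A$ with $\ell(k)=1$. The map $A\to L[k]/k^2$ given by $f\mapsto f(x_0)+\ell(f)k$ is $L[k]/k^2$-linear. It carries $c$ to a lift of $c(x_0)$ in $\rH^1(\cR_{L[k]/k^2}(\chi_\cyc(1+k\xi)))$. The obstruction to such a lift is $c(x_0)\cup\xi$, so this cup product vanishes. By local class field theory $\xi(\bq)=0$.
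\end{proof}

\section{Improved Friedberg--Jacquet functionals}\label{s2}

We keep $\pi$ and its regular refinement, and assume that $\pi$ has an $(\eta,\psi)$-Shalika model. We first compute the zeta integral which gives the interpolation factor, and then construct its two improvements.

\subsection*{Notation and measures}
Put
\[
u(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\qquad\bar u(X)=\begin{pmatrix}1&0\\X&1\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad t=\begin{pmatrix}p&0\\0&1\end{pmatrix}.
\]
An element $h=(h_1,h_2)\in H$ acts on $M_n(F)$ by $h\cdot X=h_1Xh_2^{-1}$, and we put $\nu(h)=\det h_1/\det h_2$. Let $\B=M_n(\cO)$, $U_0=u(\B)$ and $H^+=\{h:h\cdot\B\subset\B\}$. For $m\geqslant2$ let
\[
K_m=1+p^m\B,\qquad H_m=K_m\times K_m,\qquad J_m=U_0H_m\bar u(p^m\B).
\]
Let $\cH_m$ be the Hecke algebra of $(H,H_m)$. The Haar measure on $G_n$ gives $K_m$ volume $|p|^{mn^2}$, and $\mathbf e_m$ is the characteristic function of $K_m$ divided by this volume. Fourier transforms on $M_n(F)$ use the kernel $\psi(\tr XY)$ and the self-dual measure.

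\subsection{Statement of the local results}\label{ss:local}

Let $\bH$ be a smooth representation of the monoid $U_0H^+$. Then $H^+$ acts on $\bH^{U_0}$ by $h*\Phi=\sum_{X\in\B/h\cdot\B}u(X)h\Phi$. Write $\bU$ for the action of $t$. Let $\bJ\subset\bH^{U_0}$ be a stable subspace on which $\bU$ is bijective. The action on $\bJ$ extends to a smooth representation of $H$. For $\phi\in C^\infty(\B)$ and $\Phi\in\bJ$ put
\[
[\phi,\Phi]=\sum_{X\in\B/p^\beta\B}\phi(X)\,u(X)t^\beta\,\bU^{-\beta}\Phi\in\bH\qquad(\beta\gg0).
\]
Grouping terms shows that this is independent of $\beta$, and that $[\mathbf 1_{X+h\cdot\B},\Phi]=u(X)h(h^{-1}*\Phi)$ for $h\in H^+$. Hence
\begin{equation}\label{eq:bracket}
h[\phi,\Phi]=[h\phi,h*\Phi]\qquad(h\in H^+),
\end{equation}
where $(h\phi)(X)=\phi(h^{-1}\cdot X)$. We set
\[
\Xi_m\Phi=[\mathbf e_m,\Phi]=|p|^{-mn^2}u(1)t^m\,\bU^{-m}\Phi .
\]

Let $\bs=\sigma^+|\det|^{-n/2}\boxtimes\sigma^-|\det|^{n/2}$. The normalized induction $I$ of $\sigma^+\boxtimes\sigma^-$ from $\overline Q$ is the space of smooth sections of the bundle on $G/\overline Q$ with fibre $\bs$. The sections supported on the cell $U\overline Q/\overline Q$ form the $Q$-module $C_c^\infty(M_n(F))\otimes\bs$. Lemma \ref{l:reg}(2) and Bernstein's second adjunction give a surjection $I\to\pi$. The sections $\mathbf 1_\B\otimes v$ generate $I$, so they define an embedding $\bs\subset\pi^{U_0}$ for the $*$-action. With $(\bH,\bJ)=(\pi,\bs)$, the vector $[\phi,v]$ is the image of $\phi\otimes v$.

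The space $\bs^{H_m}$ is fixed by $J_m$. Define elements of the group algebra of $G$ by $w^+=1$ and $w^-=\det\rho^+(-1)\cdot w$. The identity
\begin{equation}\label{eq:w}
w\,u(1)t^m=u(1)t^m\cdot(-1,1)\cdot\bar u(p^m)
\end{equation}
shows that $w^\pm\Xi_mv=\Xi_mv$ for $v\in\bs^{H_m}$.

Let $\mathcal S$ be the Shalika functional, so that $\mathcal S((x,x)u(X)\varphi)=\eta(\det x)\psi(\tr X)\mathcal S(\varphi)$. Put
\[
\zeta(z,\chi,\varphi)=\frac1{L(z+\frac12,\pi\otimes\chi)}\int_{G_n}\mathcal S\big((x,1)\varphi\big)\chi(\det x)|\det x|^z\,dx,\qquad\zeta(z,\varphi)=\zeta(z,\mathbf 1,\varphi).
\]
By \cite[Props.~3.1, 3.2]{FJ} this is entire in $z$, and $\zeta(z,\varphi)$ is identically $1$ for a suitable $\varphi$. We have $\zeta(z,h\varphi)=|\nu(h)|^{-z}\eta(\det h_2)\zeta(z,\varphi)$.

\begin{theorem}\label{t:zeta}
There is a non-zero linear form $\beta$ on $\bs$ such that
\[
\zeta(z,\chi,\Xi_mv)=e(\chi,z)\,\beta(v)
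\]
whenever $v\in\bs^{H_m}$ and $\chi$ is trivial on $1+p^m\cO$.
\end{theorem}

At parahoric level the non-vanishing of $\beta$ is the main local result of \cite{DJ}, proved there with Shalika local coefficients. For related computations of the interpolation factor see \cite{Geh,LS}.

For an irreducible representation $\sigma$ of $G_n$ let $P_\sigma(T)=\prod_\xi(1-\xi(\varpi)q^{-1/2}T)$, where $\xi$ runs with multiplicity over the unramified characters in the cuspidal support of $\sigma$. Then $P_\sigma(q^{-z})L(z+\frac12,\sigma)$ is a polynomial in $q^{-z}$. The coefficients of $P_\sigma$ are regular functions on the Bernstein variety. By \cite{BD} there are therefore polynomials $P^\pm(T)$, with coefficients in the centre of $\cH_m$, such that for all irreducible $\sigma_1,\sigma_2$
\[
P^+(T)=P_{\sigma_1^\vee}(T),\qquad P^-(T)=P_{\sigma_2}(T)\qquad\text{on }\ \sigma_1|\det|^{-n/2}\boxtimes\sigma_2|\det|^{n/2}.
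\]
Suppose that $e(z)$ has a simple zero at $0$. By Lemma \ref{l:reg}(3), both polynomials have a simple root at $T=1$ on $\bs$. Let $d^\pm\in L^\times$ be their derivatives there, and define the central elements
\[
\cE^\pm=\mp P^\pm(1)/d^\pm\in\cH_m .
\]
On $\bs\otimes|\det h_1h_2|^z$ both act by scalars of the form $(1-q^z)(1+O(z))$.

\begin{theorem}\label{t:improved}
Suppose that $e(z)$ has a simple zero at $0$, and let $m$ be large. There are functions $\phi^\pm\in C^\infty(\B)$, and elements $f^\pm\in\cH_m$ acting as the identity on $\bs^{H_m}$, with the following properties.
\begin{enumerate}
\item Let $(\bH,\bJ)$ be any pair as above. Let $\ell$ be a linear map on $\bH$ which is invariant under $H^+\cap(G_n\times1)$ for the sign $+$, or under $H^+\cap(1\times G_n)$ for the sign $-$. Then
\[
\ell(\Xi_mf^\pm\Phi)=\ell([\phi^\pm,\cE^\pm\Phi])\qquad\text{for all }\Phi\in\bJ^{H_m}.
\]
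\item For $v\in\bs^{H_m}$ we have $\zeta(0,w^\pm[\phi^\pm,v])=e^*\beta(v)$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{t:zeta}}

Pull $\mathcal S$ back to $I$. Its equivariance under $U$ shows that $\mathcal S(\phi\otimes v)=\widehat\phi(1)\beta(v)$ for some linear form $\beta$ on $\bs$. The unnormalized zeta integral of $\phi\otimes v$ is therefore
\[
\int_{G_n}\widehat\phi(x)\,\beta(\sigma^+(x)v)\,\chi(\det x)|\det x|^{z+n/2}\,dx .
\]
This is a Godement--Jacquet integral for $\sigma^+\otimes\chi$ at the point $z+\frac12$. By the local functional equation \cite[Thm.~3.3]{GJ} it equals
\[
\gamma\big(z+\tfrac12,\sigma^+\otimes\chi,\psi^{-1}\big)^{-1}\int_{G_n}\phi(x)\,\beta(\sigma^+(x^{-1})v)\,\chi(\det x)^{-1}|\det x|^{n/2-z}\,dx .
\]
For $\phi=\mathbf e_m$ the last integral is $\beta(v)$. This proves the formula.

Suppose that $\beta=0$. Then for every $z$ the non-zero $H$-equivariant functional $\zeta(z,\cdot)$ on $I$ kills the sections supported on the open $H$-orbit, which is $G_n\subset M_n(F)$. So some other orbit carries a non-zero functional with the same equivariance. We show that this fails for generic $z$.

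Identify $G/\overline Q$ with the set of $n$-dimensional subspaces $P\subset F^n\oplus F^n$. The factor $\sigma^+$ of the fibre at $P$ is a representation of $\GL(F^{2n}/P)$, and $\sigma^-$ is a representation of $\GL(P)$. The orbits are indexed by the dimensions $i$ and $j$ of the intersections of $P$ with the first and second summand. Assume that $i+j>0$. Let $P_1,P_2$ be the two projections of $P$, and choose complements $B_1,B_2$ to them. These have dimensions $j$ and $i$.

The stabilizer $S\subset H$ of $P$ contains the unipotent group $\Hom(B_1,P_1)\times\Hom(B_2,P_2)$. It also contains the elements $b(x)$ which act by $x\in F^\times$ on $B_1\oplus B_2$ and trivially on $P_1\oplus P_2$. All of these act trivially on $P$. The unipotent group surjects onto the unipotent radical of the parabolic subgroup of $\GL(F^{2n}/P)$ stabilizing $(P_1\oplus P_2)/P$, which has type $(n-i-j,i+j)$.

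By Frobenius reciprocity, a functional on the orbit is a linear form on $\bs$ on which $S$ acts by
\[
|\nu(h)|^{-z}\,\eta(\det h_2)\,\big|\det(\operatorname{Ad}h\mid\operatorname{Lie}S)\big| .
\]
It factors through the Jacquet module of $\sigma^+$ for that parabolic subgroup. Comparing the actions of $b(x)$, we find a Weil subrepresentation $\mu\subset\rho^+$ of dimension $i+j$ with
\[
\det\mu(x)\,|x|^{-(i+j)(2n-i-j)/2}=|x|^{z(i-j)}\,\eta(x)^i\,|x|^{-i(n-i)-j(n-j)} .
\]
If $i\neq j$, this holds for only finitely many values of $q^z$. If $i=j$, it says that $\det\mu=\eta^i$, which contradicts Lemma \ref{l:reg}(1). Hence $\beta\ne0$.\qed

\subsection{Proof of Theorem \ref{t:improved}}

We prove (1) for the sign $-$. Transposition on $M_n(F)$ and the automorphism $x\mapsto{}^tx^{-1}$ of $G_n$ reduce the other sign to this one, with $(\sigma^+)^\vee$ in place of $\sigma^-$. Regard the coefficients of $P^-(T)$ as $K_m$-bi-invariant functions on $G_n=1\times G_n$. For $\phi\in C_c^\infty(M_n(F))$ and $f\in C_c^\infty(G_n)$ put $(\phi\star f)(X)=\int\phi(Xx^{-1})f(x)\,dx$. Put also
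\[
Z(z,\phi,\sigma)=\int_{G_n}\phi(x)\sigma(x)|\det x|^{z+n/2}\,dx .
\]
The next lemma extends Tamagawa's identity for the spherical Hecke algebra.

\begin{lemma}\label{l:PW}
If $\phi\in C_c^\infty(M_n(F))$ is $K_m$-bi-invariant, then $f=\phi\star P^-(1)$ belongs to $C_c^\infty(G_n)$. For irreducible $\sigma$ it acts on $\sigma|\det|^{n/2}$ by the value at $z=0$ of $P_\sigma(q^{-z})Z(z,\phi,\sigma)$.
\end{lemma}

\begin{proof}
Let $f_l\in C_c^\infty(G_n)$ be the restriction of $f$ to $\{\ord\det=l\}$. It is zero for $l\ll0$. The coefficient of $T^i$ in $P^-(T)$ is homogeneous of degree $i$ under unramified twists, so it is supported on $\{\ord\det=i\}$. Hence the series $\sum_lf_lq^{-lz}$ acts on $\sigma|\det|^{n/2}$ by $P_\sigma(q^{-z})Z(z,\phi,\sigma)$. By \cite[Thm.~3.3]{GJ} this is a Laurent polynomial in $q^{-z}$. So each irreducible representation is killed by $f_l$ for all large $l$.

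We make this uniform. Only finitely many inertial classes $[M,\sigma_0]$ have $K_m$-fixed vectors. For each of them and each $l_0$, consider the unramified characters $\xi$ of $M$ such that every $f_l$ with $l\geqslant l_0$ kills the parabolic induction of $\sigma_0\xi$. They form a Zariski closed subset of a complex torus. As $l_0$ varies, these subsets cover the dense open set where the induction is irreducible. Since $\C$ is uncountable, one of them is the whole torus. Thus for $l\gg0$ the function $f_l$ kills every irreducible representation, and so is zero. Being locally constant, $f$ also vanishes on singular matrices.
\end{proof}

By Lemma \ref{l:reg}(3), $L(z+\frac12,\sigma^-)$ has a simple pole at $0$ and $P_{\sigma^-}(q^{-z})$ has a simple zero. The same holds for $(\sigma^+)^\vee$. The $L$-factor is the greatest common divisor of the Godement--Jacquet integrals. So for large $m$ there is a $K_m$-bi-invariant $\phi$ such that $\phi\star\cE^-$ acts non-trivially on $(\sigma^-|\det|^{n/2})^{K_m}$.

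By Burnside's theorem, the operators obtained in this way form a two-sided ideal in the endomorphism algebra of that space. We can therefore choose $\phi^-$ so that $f^-=\phi^-\star\cE^-$ acts as the identity. After translating by a central element and rescaling, $\phi^-$ is supported in $\B$.

By \eqref{eq:bracket} the bilinear map $B(\phi,\Phi)=\ell([\phi,\Phi])$ is invariant under $H^+\cap(1\times G_n)$. Using the central elements $(1,p^{-l})$, it extends to a $(1\times G_n)$-invariant bilinear map on $C_c^\infty(M_n(F))\times\bJ$. Invariance gives $B(\phi\star f,\Phi)=B(\phi,f\Phi)$. Therefore
\[
\ell(\Xi_mf^-\Phi)=B(\mathbf e_m,f^-\Phi)=B(f^-,\Phi)=B(\phi^-\star\cE^-,\Phi)=\ell([\phi^-,\cE^-\Phi]),
\]
which proves (1).

For (2), apply (1) to $\bH=\pi\otimes|\det|^z$, the corresponding twist of $\bs$, and $\ell=\zeta(z,w^\pm\,\cdot\,)$. This $\ell$ has the required invariance, and twisting does not change the bracket. On the twist, $f^\pm$ acts by $1+O(z)$ and $\cE^\pm$ by $(1-q^z)(1+O(z))$. By \eqref{eq:w} and Theorem \ref{t:zeta} we obtain
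\[
e(z)\big(\beta(v)+O(z)\big)=(1-q^z)(1+O(z))\,\zeta(z,w^\pm[\phi^\pm,v]).
\]
Divide by $1-q^z$ and let $z\to0$.\qed

\section{$p$-adic families and the trivial zero formula}\label{s3}

Now $F$ is totally real, $S_p$ is its set of primes above $p$, and $F_p=F\otimes\Q_p$. We regard $G$, $H$, $U$ and $\overline U$ as groups over $F$. The objects of \S\ref{s2} carry a subscript $\fp$, and the same symbol without a subscript denotes the product over $S_p$.

\subsection{The automorphic setup}\label{ss:setup}

Let $\pi$ be a unitary RASCAR with an $(\eta,\psi)$-Shalika model. Its weight $\lambda=(\lambda_{\tau,i})$ satisfies $\lambda_{\tau,i}=-\lambda_{\tau,2n+1-i}$ for each embedding $\tau$, so the algebraic representation $V_\lambda$ is self-dual. The character $\eta$ has finite order and is trivial at infinity. The critical values are the $L(\pi\otimes\chi,j+\frac12)$ with $|j|\leqslant\min_\tau\lambda_{\tau,n}$.

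We use the following facts about any unitary regular algebraic cuspidal $\pi$ of weight $\lambda$ with $\pi\cong\pi^\vee\otimes\eta$; see \cite{Car1,Car2} and \cite[\S2.1]{BLGGT}. All its local components are tempered. There is a semisimple representation $V_\pi$ of $\Gal_F$ with $L(V_\pi,z)=L(\pi,z+\frac12)$. At $\fp\mid p$ it is de Rham, with filtration jumps $\lambda_{\tau,i}+n-i$ and Frobenius semisimplified Weil--Deligne representation $\rec(\pi_\fp)\otimes|\cdot|^{1/2}$.

Let $\widetilde\pi$ be a choice of regular refinement at each $\fp\mid p$. We use levels $K=K^pJ_m$, where $K^p$ is a principal congruence subgroup and $K$ is small enough that $\eta\circ\det$ is trivial on it. Let $Y_K=G(F)\backslash G(\A_F)/KK_\infty$, with $K_\infty=\prod_\tau\R_{>0}\mathrm{SO}(2n)$. Let $\cH$ be the tensor product of $\cH_m$ with the full Hecke algebra of $K^p$. We take $K$ small enough that
\[
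\Pi=(\pi_f^p)^{K^p}\otimes\bs^{H_m}
\]
is non-zero. It is then an absolutely irreducible $\cH$-module. Let $\bT\subset\cH$ be the central subalgebra generated by the spherical Hecke operators at the good places and by the centre of $H(F_p)$. Let $\fm\subset\bT$ be the annihilator of $\Pi$.

By the Iwahori factorization of $J_m$, the $*$-action of $H_mhH_m$ on $J_m$-invariants is the usual operator $[J_mhJ_m]$ for $h\in H^+$. So $\cH$ acts on the part of any cohomology group below on which $\bU$ is invertible. By Franke's theorem, strong multiplicity one, Casselman's canonical lifting and Lemma \ref{l:reg}(2),
\begin{equation}\label{eq:classical}
\rH^i_c(Y_K,V_\lambda)_\fm=\rH^i(Y_K,V_\lambda)_\fm=\rH^i(\mathfrak g,K_\infty;\pi_\infty\otimes V_\lambda)\otimes\Pi
\end{equation}
after extension of scalars; compare \cite[Prop.~2.3]{BDW}. The first factor vanishes above the degree $\sd=[F:\Q](n^2+n-1)$. In degree $\sd$, its $\epsilon$-part is a line for each character $\epsilon$ of $\pi_0(G(F_\infty))$. We denote a generator by $[\pi_\infty]^\epsilon$.

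Let $R$ be the affinoid algebra of a small polydisc around $0$ with coordinates $k=(k_\fp)_{\fp\mid p}$. We shrink the polydisc freely. Let $\Lambda$ be the ring of germs of analytic functions at $0$, a Henselian regular local ring. For $x\in F_p^\times$ put $\langle x\rangle^k=\prod_\fp\exp(k_\fp\log_p\Nm x_\fp)$.

The set $\Delta=U_0H^+\bar u(p^2\B)$ is a monoid containing $J_m$. For $\delta\in\Delta$ and $X\in\B$ we have $\delta u(X)\in u(\delta\cdot X)\,\mathbf j(\delta,X)\,\overline U$ for unique $\delta\cdot X\in\B$ and $\mathbf j(\delta,X)\in H(F_p)$. Let $W=V_\lambda^{\overline U}$. Let $\mathcal A$ be the Banach space of functions $\B\to W^*$ given by one convergent power series in $\Z_p$-coordinates. Then $\Delta$ acts on $\mathcal A\widehat\otimes R$ by
\[
(f|\delta)(X)(y)=\langle\nu(\mathbf j(\delta,X))\rangle^{-k}\,f(\delta\cdot X)\big(\mathbf j(\delta,X)y\big)\qquad(y\in W),
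\]
and dually on $\cD_R=\mathcal A^*\widehat\otimes R$. These are the parabolic distributions of \cite{BW,BDW}. The centre of $G(F_p)$ acts trivially and $t$ acts compactly. For $?\in\{c,\emptyset\}$ and any slope bound, the bounded slope part of $\rH_?^\bullet(Y_K,\cD_R)$ is computed, after shrinking, by a bounded complex of finite projective $R$-modules compatible with base change \cite{Han,BW}. We write $\rH^\bullet_?(\cD_\Lambda)_\fm$ for the direct summand of its extension to $\Lambda$ which belongs to the maximal ideal $(\fm_\Lambda,\fm)$.

Call a point $k$ \emph{algebraic} if each $k_\fp$ is a non-negative multiple of $2(p-1)$. Then put $\lambda_{k,\tau}=\lambda_\tau+k_\fp(1,\dots,1,-1,\dots,-1)$ for $\tau\mid\fp$, and $|\nu|^k=\prod_\fp|\nu|_\fp^{k_\fp}$. Dual to the inclusion in $\mathcal A$ of the functions $X\mapsto\ell(u(X)\,\cdot\,)$, for $\ell\in V_{\lambda_k}^*$, is a $\Delta$-equivariant map
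\[
\spe_k:\cD_k\to V_{\lambda_k}\otimes|\nu|^{-k}.
\]
For non-zero eigenvalues $\alpha_\fp$ of the $\bU_\fp$, define the slopes $h_\fp=v_p(\alpha_\fp)+\sum_{\tau\mid\fp}\sum_{i\leqslant n}\lambda_{\tau,i}$. They are \emph{non-critical} at $k$ if
\begin{equation}\label{eq:slope}
h_\fp<1+2k_\fp+2\min_{\tau\mid\fp}\lambda_{\tau,n}\qquad\text{for all }\fp\mid p.
\end{equation}
The control theorem \cite{BW} says that $\spe_k$ is then an isomorphism on the corresponding generalized eigenspaces in $\rH_c^\bullet$ and $\rH^\bullet$. It holds at any level, because it is an estimate on coefficients. Indeed, the image of $V_{\lambda_k}^*$ contains all polynomials whose degree in the $\fp$-variables is less than the right side of \eqref{eq:slope} for every $\fp$.

\begin{definition}\label{d:nc}
The refinement $\widetilde\pi$ is \emph{non-critical} if
\begin{enumerate}
\item $\spe_0:\rH^\bullet_?(Y_K,\cD_0)_\fm\to\rH^\bullet_?(Y_K,V_\lambda)_\fm$ is an isomorphism for $?\in\{c,\emptyset\}$ and all $K$ as above;
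\item $D_\fp$ is transverse for each $\fp\in E$.
\end{enumerate}
\end{definition}

Condition (1) is the strong non-criticality of \cite[Def.~3.14]{BDW} at these levels. Condition (2) is needed to define $\sL_\fp$. Both hold if $\widetilde\pi$ satisfies \eqref{eq:slope} with $k=0$. For (2), note that $h_\fp$ is the Newton number of $D_\fp$ minus the sum of the negative filtration jumps. If $D_\fp$ met $\Fil^0$ at $\tau$, its Hodge number would exceed that sum by at least $2\lambda_{\tau,n}+1$. This would contradict weak admissibility.

\subsection{The family through $\widetilde\pi$}

From now on $\widetilde\pi$ is non-critical. Fix a sign $\epsilon$ and put $M=\rH^\sd_c(\cD_\Lambda)^\epsilon_\fm$.

\begin{theorem}\label{t:family}
The $\Lambda$-module $M$ is free, $M/\fm_\Lambda M=\Pi$, and the centre of $\cH$ acts on $M$ by scalars. Let $k$ be an algebraic point which is $p$-adically close to $0$ and has all $k_\fp$ large. Then the specialization of these scalars at $k$ is, up to the twist by $|\nu|^{-k}$, an eigensystem of a cuspidal representation $\pi_k\cong\pi_k^\vee\otimes\eta$ of weight $\lambda_k$.
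\end{theorem}

\begin{proof}
By \eqref{eq:classical} and Nakayama's lemma, $\rH^i_c(\cD_\Lambda)_\fm=0$ for $i>\sd$. Hence $M$ commutes with base change, and $M/\fm_\Lambda M=\Pi$. The image of $\Lambda\otimes\cH$ in $\End M$ is a finite $\Lambda$-algebra. It surjects onto $\End_L\Pi$, with kernel in its Jacobson radical. As $\Lambda$ is Henselian, matrix units lift. So $M$ is a sum of isomorphic cyclic modules, that is, $M$ is free over $\Lambda/\mathfrak a$ for some ideal $\mathfrak a$. Moreover the image is all of $\End M$, so central elements act by scalars.

The sequence $0\to\fm_\Lambda\to\Lambda\to L\to0$, applied to the coefficients, gives a surjection
\begin{equation}\label{eq:tor}
\rH_c^{\sd-1}(Y_K,\cD_0)^\epsilon_\fm\twoheadrightarrow\Tor_1^\Lambda(M,L)=(\mathfrak a/\fm_\Lambda\mathfrak a)\otimes_L\rH^\sd_c(Y_K,\cD_0)^\epsilon_\fm .
\end{equation}
The equality is functorial for endomorphisms of $M$. We show that the map is zero.

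Let $\theta(g)=J\,{}^tg^{-1}J^{-1}$, where $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $\theta u(X)=u({}^tX)$ and $\theta(h_1,h_2)=({}^th_2^{-1},{}^th_1^{-1})$. So $\theta$ preserves $\Delta$, $\nu$, $K$ and $K_\infty$. Choose an isomorphism $\theta_V$ from $V_\lambda$ to its $\theta$-twist. Together with $X\mapsto{}^tX$ it defines an $R$-linear automorphism $\theta_\cD$ of $\cD_R$ with $\theta_\cD\delta=\theta(\delta)\theta_\cD$. On sections of the local system put
\[
(\vartheta\Phi)(g)=\eta(\det g)\,\theta_\cD\Phi(\theta g).
\]
This defines an $R$-linear automorphism of cohomology which is compatible with $\spe_0$ and preserves signs. It satisfies $\vartheta g\vartheta^{-1}=\eta(\det g)\theta(g)$ for $g\in\Delta\times G(\A_{F,f}^p)$. It preserves slopes, since $\theta(t)t^{-1}$ is central and acts with finite order. It preserves $\fm$, since $\pi\cong\pi^\vee\otimes\eta$ and $\det\rho_\fp^+\det\rho_\fp^-=\eta_\fp^n$. Thus \eqref{eq:tor} commutes with $\vartheta$ as well as with $\cH$.

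We claim that $\vartheta$ acts on \eqref{eq:classical} as $(-1)^i\otimes\vartheta_\Pi$, with $\vartheta_\Pi$ independent of $i$. By multiplicity one, $\varphi\mapsto\eta(\det g)\varphi(\theta g)$ preserves the space of $\pi$. It factors into an archimedean and a finite part. The element $J\in K_\infty$ acts trivially on $(\mathfrak g,K_\infty)$-cohomology. At infinity we may therefore replace $\theta$ by the Cartan involution, which is trivial on the orthogonal group and is $-1$ on the tangent space $\mathfrak s$ of the symmetric space.

On $G(F_\infty)^\circ$, the representation $\pi_\infty$ is a sum of distinct modules $A_{\mathfrak b}(\lambda)$, where $\mathfrak b$ is a Borel subalgebra stable under the Cartan involution. They are permuted transitively by $\pi_0(G(F_\infty))$. By \cite[\S5]{VZ}, the cohomology of such a summand is $\Hom_{K_\infty}(\wedge^i\mathfrak s\otimes V_\lambda^*,A_{\mathfrak b}(\lambda))$. Moreover, each element is determined by its restriction to $\wedge^i\mathfrak s$ tensored with the $\mathfrak b$-highest weight line of $V_\lambda^*$. Its values lie in the lowest $K_\infty$-type, which has multiplicity one. The involution acts by a scalar on that line and on that $K_\infty$-type, and by $(-1)^i$ on $\wedge^i\mathfrak s$. The resulting scalar is the same for all summands, because $\vartheta$ commutes with $\pi_0(G(F_\infty))$. This proves the claim.

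Choose $x\in\cH$ acting on $\Pi$ as $\vartheta_\Pi^{-1}$. Then $x\vartheta$ acts by $(-1)^{\sd-1}$ on the source of \eqref{eq:tor} and by $(-1)^\sd$ on the target. So the target is zero. Hence $\mathfrak a=0$ and $M$ is free.

The same argument shows that $\rH^\sd(\cD_\Lambda)_\fm^\epsilon$ is free. The natural map from $M$ to this module is an isomorphism modulo $\fm_\Lambda$, hence an isomorphism. Spread these statements out over $R$, and shrink so that the eigenvalues of the $\bU_\fp$ have constant valuation. For $k$ as in the theorem, \eqref{eq:slope} holds. So the eigensystem at $k$ occurs in the interior cohomology of $V_{\lambda_k}$, and therefore in a discrete automorphic representation $\pi_k$ of weight $\lambda_k$ \cite[Ch.~3]{HR}.

At a fixed good place $v$, no two Satake parameters of $\pi_v$ have ratio $q_v$. This remains true for $k$ near $0$. By the classification of the residual spectrum \cite{MW}, $\pi_k$ is cuspidal. Finally, $T$ and $\vartheta T\vartheta^{-1}$ act on $M$ by the same scalar for $T\in\bT$. By strong multiplicity one, $\pi_k\cong\pi_k^\vee\otimes\eta$.
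\end{proof}

We now regard $M$ as a free direct summand of $\rH_c^\sd(Y_K,\cD_R)$. Assume that the local zeros are simple, and view $\cE_\fp^\pm$ as elements of $R$ for $\fp\in E$. They vanish at $k=0$.

\begin{proposition}\label{p:derivative}
For $\fp\in E$ we have $\cE_\fp^--\cE_\fp^+\equiv2\sL_\fp k_\fp\pmod{\fm_\Lambda^2}$.
\end{proposition}

\begin{proof}
We drop the subscript $\fp$ from local objects. By Hensel's lemma there are $a^\pm\in1+\fm_\Lambda$ with $P^+(a^+)=P^-(1/a^-)=0$. By the definition of $\cE^\pm$,
\[
\cE^\pm\equiv a^\pm-1\pmod{\fm_\Lambda^2}.
\]
By Lemma \ref{l:reg}(3), $P^+(qa^+)$ and $P^-(q/a^-)$ are units.

Let $k$ be as in Theorem \ref{t:family}. The normalized Jacquet module of $\pi_{k,\fp}$ has a constituent $\sigma_k^+|\det|^{k_\fp}\boxtimes\sigma_k^-|\det|^{-k_\fp}$ such that the centre of $\cH_m$ acts on $M_k$ as it does on $\sigma_k^+|\det|^{-n/2}\boxtimes\sigma_k^-|\det|^{n/2}$. The central character of $\sigma_k^+$ is the specialization of a smooth character $\omega:F_\fp^\times\to R^\times$. The cuspidal support of $\sigma_k^\pm$ contains $|\cdot|^{\pm1/2}\unr(a^\pm(k))$ and does not contain $|\cdot|^{\mp1/2}\unr(a^\pm(k))$.

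The Frobenius eigenvalues of $\rec(\sigma_k^\pm)$ have bounded valuations, because the cuspidal supports vary in an affinoid family. For large $k_\fp$, those of $\sigma_k^+|\det|^{k_\fp}$ thus have much smaller valuation than those of $\sigma_k^-|\det|^{-k_\fp}$. They cut out an $N$-stable submodule $D_k\subset D_{\mathrm{pst}}(V_{\pi_k})$ of rank $n$, whose determinant occurs once in the $n$-th exterior power. Its slope is the constant $h_\fp$, so $D_k$ is transverse by the argument following Definition \ref{d:nc}. Its filtration jumps are therefore $\leqslant-1-k_\fp$, and those of the quotient are $\geqslant k_\fp$.

It follows that conditions (a) and (b) of Proposition \ref{p:CGS} hold for $V_{\pi_k}$, with
\begin{gather*}
\delta(x)=\omega(x)|x|^{n/2}\langle x\rangle^{nk}\prod_{\tau\mid\fp}\tau(x)^{\lambda_{\tau,1}+\dots+\lambda_{\tau,n}+n(n+1)/2},\\
\delta^+=\chi_\cyc\,\langle\cdot\rangle^{k}\unr(a^+),\qquad\delta^-=\langle\cdot\rangle^{-k}\unr(a^-).
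\end{gather*}
Indeed, the maps in (b) exist on Weil--Deligne representations by the statement about cuspidal supports. They respect filtrations by the bounds on the jumps.

Restrict to a disc $\mathcal B$ in the line spanned by a vector $\mathbf v\in\Z_{>0}^{S_p}$. The points of Theorem \ref{t:family} accumulate at $0\in\mathcal B$. The spherical Hecke eigenvalues are power bounded, so they lie in a compact subring of $\cO(\mathcal B)$ after shrinking. By \cite[Prop.~7.1.1]{Ch}, the traces of the $V_{\pi_k}$ interpolate to a continuous pseudocharacter over $\mathcal B$. Its value at $0$ is the trace of $V_\pi$.

By \cite[Lem.~7.8.11]{BC}, this pseudocharacter is the trace of a family $\mathcal V$ over a smooth connected curve $C$, finite over $\mathcal B$, with all but finitely many fibres semisimple. A fibre above $0$ has a filtration with associated graded $V_\pi$. Proposition \ref{p:CGS} now gives
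\[
2\mathbf v_\fp\log_p\Nm\bq+\partial_{\mathbf v}(a^+-a^-)(0)\cdot\ord\bq=0 .
\]
The vectors $\mathbf v$ span the tangent space at $0$, and the proposition follows.
\end{proof}

\subsection{Automorphic $p$-adic $L$-functions}\label{ss:Lp}

We use the evaluation maps of \cite{DJR,BDW}, written so that they make sense on both charts of the Grassmannian. Let $\bH=\varinjlim_K\rH^\sd_c(Y_K,\cD_R)$, the limit being over all small open compact subgroups. It is a smooth representation of $\Delta$, which acts on sections by $(\delta\Phi)(g)=\delta\cdot\Phi(g\delta)$.

For $K'\subset H(\A_{F,f})$ small, consider the oriented manifold
\[
Y'_{K'}=H(F)\backslash H(\A_F)\big/K'\prod_\tau\R_{>0}\big(\mathrm{SO}(n)\times\mathrm{SO}(n)\big).
\]
It has dimension $\sd$, and $h\mapsto hg$ maps it properly to $Y_K$ when $K'\subset gKg^{-1}$. We write $\int_{Y'}$ for integration over $Y'_{K'}$ divided by its degree over a fixed level. This is independent of $K'$ and invariant under $H(\A_{F,f})$.

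For critical $j$ there is a linear form $\ell_j\neq0$ on $V_\lambda$, unique up to a scalar, with $\ell_j\circ h=(\Nm\nu(h))^j\ell_j$ \cite[\S6]{GR}. Since $Hu(1)\overline Q$ is dense in $G$, the form $y\mapsto\ell_j(u(1)y)$ on $W$ is non-zero. It is invariant under the diagonal $\GL_n$. By Schur's lemma we can scale the $\ell_j$ so that it is independent of $j$. Then
\begin{equation}\label{eq:branch}
\ell_j(gy)=\Nm(\det b/\det d)^j\,\ell_0(gy)\qquad\text{for }g=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in Hu(1)\overline Q,\quad y\in W.
\end{equation}

Let $\Gal_p$ be the Galois group of the maximal abelian extension of $F$ unramified outside $p\infty$. Let $\kappa:\Gal_p\to A^\times$ be a continuous character with values in an affinoid $R$-algebra, viewed as an idele class character. For $g\in G(F_p)$ with $\det b\det d$ invertible, define
\begin{equation}\label{eq:f}
\mathbf f(g)(y)=\ell_0(gy)\;\kappa\Big(\frac{\det b}{\det d}\Big)\Big\langle\frac{\det b\det d}{\det g}\Big\rangle^{k}\qquad(y\in W).
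\end{equation}
Put $\mathbf f_g(X)=\mathbf f(gu(X))$. Directly from the definitions,
\[
\mathbf f_{g\delta}=\mathbf f_g|\delta\quad(\delta\in\Delta),\qquad\mathbf f_{hg}=\kappa(\nu(h))\,\mathbf f_g\quad(h\in H(F_p)).
\]
Suppose that $\mathbf f_g$ belongs to $\mathcal A\widehat\otimes A$. These identities show that the integrand in
\[
\Ev_g(\Phi)=\int_{Y'}\kappa(\nu(h))\,\eta(\det h_2)^{-1}\,\big\langle\Phi(hg),\mathbf f_g\big\rangle
\]
defines a map from the pulled back local system to the constant sheaf $A$, for small $K'$. We obtain $R$-linear maps $\Ev_g:\bH\to A$, compatible with change of $A$, such that
\begin{equation}\label{eq:equivariance}
\Ev_{hg\delta}(\Phi)=\eta(\det h_2)\Ev_g(\delta\Phi)\qquad(h\in H(F_p),\ \delta\in\Delta).
\end{equation}
If $\kappa$ has constant signs at infinity, these maps factor through a single sign component $\epsilon(\kappa)$, which depends only on those signs. For a formal sum $\sum c_ig_i\Phi_i$ we write $\Ev(\sum c_ig_i\Phi_i)=\sum c_i\Ev_{g_i}(\Phi_i)$.

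Let $\chi$ be a finite order character of $\Gal_p$, let $j$ be critical, and put $\kappa=\chi\chi_\cyc^j$. The same integral with $g=1$, with coefficients $V_\lambda$, and with $\ell_j$ in place of $\mathbf f_g$, is the classical modular symbol $\Ev_{\chi,j}$. By \cite{FJ,GR}, for $\epsilon=\epsilon(\kappa)$,
\begin{equation}\label{eq:FJ}
\Ev_{\chi,j}\Big([\pi_\infty]^\epsilon\otimes\bigotimes_v\varphi_v\Big)=\frac{L(\pi\otimes\chi,j+\frac12)}{\Omega_j^\epsilon}\prod_{v\nmid\infty}\zeta_v(j,\chi_v,\varphi_v).
\end{equation}
Here $1/\Omega_j^\epsilon$ depends only on $j$ and $[\pi_\infty]^\epsilon$. It is non-zero by \cite{Sun}, and its dependence on $j$ is computed in \cite{JST}. With the usual rational scaling of $[\pi_\infty]^\epsilon$, the number $\Omega_j^\epsilon$ is the Betti--Shalika period divided by the archimedean factor. We put $\Omega_{\widetilde\pi}=\Omega_0^{\epsilon(\mathbf 1)}$.

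For $v\nmid p\infty$ choose $\varphi_v$ with $\zeta_v(z,\varphi_v)=1$, spherical for almost all $v$. For $\fp\mid p$ choose $\varphi_\fp\in\bs_\fp$ with $\beta(\varphi_\fp)=1$, as Theorem \ref{t:zeta} permits. Take $K$ to fix these vectors, with $m$ large enough for Theorem \ref{t:improved} at every $\fp\in E$. Let $\Phi^\epsilon\in\rH^\sd_c(Y_K,\cD_0)_\fm$ be the unique lift of $[\pi_\infty]^\epsilon\otimes\bigotimes\varphi_v$. Working at $k=0$, define
\[
\cL_p(\widetilde\pi,\kappa)=\Ev\big(\Xi_l\Phi^{\epsilon(\kappa)}\big),\qquad L_p(\widetilde\pi,s)=\cL_p(\widetilde\pi,\langle\chi_\cyc\rangle^s),
\]
where $l\geqslant m$ is such that $\kappa$ is analytic on $1+p^l(\cO_F\otimes\Z_p)$.

\begin{proposition}\label{p:Lp}
The value $\cL_p(\widetilde\pi,\kappa)$ is independent of $l$, is a rigid analytic function of $\kappa$, and has absolute value $O(p^{l\sum h_\fp})$. For $\kappa=\chi\chi_\cyc^j$ as above and $\epsilon=\epsilon(\kappa)$,
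\[
\cL_p(\widetilde\pi,\chi\chi_\cyc^j)=\prod_{\fp\mid p}e_\fp(\chi,j)\cdot\frac{L(\pi\otimes\chi,j+\frac12)}{\Omega^\epsilon_j}.
\]
\end{proposition}

\begin{proof}
For $l'>l$ we have $u(1)t^l\bU^{-l}\Phi^\epsilon=\sum_{x\in K_l/K_{l'}}u(x)t^{l'}\bU^{-l'}\Phi^\epsilon$. Since $u(x)t^{l'}=(x,1)u(1)t^{l'}(x^{-1},1)$, all terms have the same evaluation by \eqref{eq:equivariance}. This gives independence of $l$. Analyticity follows by taking $\kappa$ universal over an affinoid.

For the bound, put $g=u(1)t^l$ and integrate at the level $H\cap gKg^{-1}$. Its degree is a constant times $p^{l[F:\Q]n^2}$, which cancels the scalar in $\Xi_l$. What remains is the pairing of a fixed bounded class with $\prod_\fp\alpha_\fp^{-l}\cdot\mathbf f_g$, whose norm is $O(p^{l\sum h_\fp})$.

For $\kappa=\chi\chi_\cyc^j$, formula \eqref{eq:branch} gives $\Ev_g(\Phi)=\Ev_{\chi,j}(g\spe_0\Phi)$. Now apply \eqref{eq:FJ} and Theorem \ref{t:zeta}.
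\end{proof}

In the settings of \cite{BDW,DJ} this is the construction given there, up to normalizations. The proof below applies to any choice of the tame vectors $\varphi_v$, with $L(\pi,\frac12)$ multiplied by $\prod_{v\nmid p\infty}\zeta_v(0,\varphi_v)$. In particular it applies to the test vectors of \cite{DJ}.

\subsection{Proof of Theorem \ref{t:main}}

Take $\epsilon=\epsilon(\mathbf 1)$, and let $\boldsymbol\Phi\in M$ be any lift of $\Phi^\epsilon$. Let $Z$ be a small polydisc with coordinates $(k,s)$, and take $\kappa=\langle\chi_\cyc\rangle^s$. Then \eqref{eq:f} reads
\[
\mathbf f(g)(y)=\ell_0(gy)\,\langle\det b\rangle^{k+s}\,\langle\det d\rangle^{k-s}\,\langle\det g\rangle^{-k}.
\]
For each $\fp\mid p$ put
\[
G_\fp^+=H(F_\fp)\Delta_\fp,\qquad G_\fp^-=H(F_\fp)\,w\,\Delta_\fp,\qquad G_\fp^0=H(F_\fp)\,u(1)t^m\Delta_\fp .
\]
By \eqref{eq:w}, $G^0_\fp\subset G^+_\fp\cap G_\fp^-$. If $g\in G_\fp^+$, the block $d$ of $gu(X)$ is a constant matrix times $1+cX$, with $c\in p^2\B$. So $\langle\det d\rangle^{k-s}$ is analytic in $X$. If $g\in G_\fp^-$, the same holds for the block $b$ and $\langle\det b\rangle^{k+s}$.

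Let $\varepsilon\in\{0,+,-\}^E$, extended by $0$ to $S_p$. Let $Z_\varepsilon\subset Z$ be defined by the equations
\[
s+\varepsilon_\fp k_\fp=0\qquad\text{for all $\fp$ with }\varepsilon_\fp\neq0 .
\]
On $Z_\varepsilon$ the exponent of $\langle\det b_\fp\rangle$ is zero if $\varepsilon_\fp=+$, and that of $\langle\det d_\fp\rangle$ is zero if $\varepsilon_\fp=-$. Omitting these factors, we see that $\mathbf f_g\in\mathcal A\widehat\otimes\cO(Z_\varepsilon)$ for all $g\in\prod_\fp G_\fp^{\varepsilon_\fp}$. Thus $\Ev_g:\bH\to\cO(Z_\varepsilon)$ is defined for these $g$ and satisfies \eqref{eq:equivariance}.

The elements $f_\fp^\pm$ of Theorem \ref{t:improved} act as the identity on $\Pi$. After shrinking, they are invertible on $M$. For $\Phi\in M$ put
\[
\Xi_\fp^0\Phi=\Xi_{m,\fp}\Phi,\qquad\Xi_\fp^\pm\Phi=w_\fp^\pm\big[\phi_\fp^\pm,(f_\fp^\pm)^{-1}\Phi\big].
\]
Each of these is a finite formal sum of terms $g\,T\Phi$. Here $g$ lies in $G_\fp^0$ or $G_\fp^\pm$ respectively, and $T$ is an endomorphism of $M$ built from Hecke operators at $\fp$. Operators at different primes commute. We may therefore define
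\[
\bL^\varepsilon=\Ev\Big(\prod_{\fp\mid p}\Xi_\fp^{\varepsilon_\fp}\,\boldsymbol\Phi\Big)\in\cO(Z_\varepsilon).
\]
For $\varepsilon=0$ this is a function $\bL(k,s)$ on $Z$ with $\bL(0,s)=L_p(\widetilde\pi,s)$. Put
\[
c=\prod_{\fp\mid p}e_\fp^*\cdot\frac{L(\pi,\frac12)}{\Omega_{\widetilde\pi}} .
\]

\begin{proposition}\label{p:faces}
\begin{enumerate}
\item Suppose that $\fp\in E$ and $\varepsilon_\fp=0$. Let $\varepsilon'$ be obtained by changing this entry to $\pm$. Then $\bL^\varepsilon|_{Z_{\varepsilon'}}=\cE_\fp^\pm\,\bL^{\varepsilon'}$.
\item If $\varepsilon\in\{+,-\}^E$, then $\bL^\varepsilon(0,0)=c$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Fix $g\in\prod_{\fp'\ne\fp}G_{\fp'}^{\varepsilon_{\fp'}}$. Define $\ell:\bH\to\cO(Z_{\varepsilon'})$ by $\ell(\Phi)=\Ev(gw_\fp^\pm\Phi)$. By \eqref{eq:equivariance} and the relation $w(1,x)=(x,1)w$, it has the invariance required in Theorem \ref{t:improved}(1). Take for $\bJ$ the $\bU_\fp$-eigenspace in $\bH^{U_{0,\fp}}$ which contains $M$.

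The element $(-1,1)\in H(F_\fp)$ acts on $M$ by a scalar of square one, hence by $\det\rho_\fp^+(-1)$. So \eqref{eq:w} and Theorem \ref{t:improved}(1) give, for $\Phi\in M$,
\[
\Ev(g\,\Xi_\fp^0\Phi)\big|_{Z_{\varepsilon'}}=\ell(\Xi_{m,\fp}\Phi)=\ell\big(\big[\phi_\fp^\pm,\cE_\fp^\pm(f_\fp^\pm)^{-1}\Phi\big]\big)=\cE_\fp^\pm\,\Ev(g\,\Xi_\fp^\pm\Phi).
\]
The last step uses that $\cE_\fp^\pm$ acts on $M$ by an element of $R$. Now sum over the terms at the other primes.

(2) At the origin $\mathbf f(g)(y)=\ell_0(gy)$, so $\Ev_g(\Phi)=\Ev_{\mathbf 1,0}(g\spe_0\Phi)$ for all $g$. Apply \eqref{eq:FJ}. The local factor is $e_\fp^*$ for $\fp\in E$ by Theorem \ref{t:improved}(2), whichever sign is chosen. It is $e_\fp(0)$ for the other $\fp\mid p$ by Theorem \ref{t:zeta}.
\end{proof}

For $\fp\in E$ let $d\cE_\fp^\pm$ be the linear term of $\cE_\fp^\pm$, a linear form in $k$. Put
\[
\mathbf l_\fp(k,s)=\sL_\fp\,s+\tfrac12\big(d\cE_\fp^++d\cE_\fp^-\big).
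\]
By Proposition \ref{p:derivative},
\begin{equation}\label{eq:l}
\mathbf l_\fp=d\cE_\fp^\pm\qquad\text{on the hyperplane }s\pm k_\fp=0 .
\end{equation}

\begin{theorem}\label{t:leading}
Modulo terms of degree greater than $r$ in $(k,s)$, we have
\[
\bL(k,s)\equiv c\prod_{\fp\in E}\mathbf l_\fp(k,s).
\]
\end{theorem}

\begin{proof}
Let $E_\varepsilon=\{\fp\in E:\varepsilon_\fp=0\}$. We show by induction on $i=|E_\varepsilon|$ that
\[
\mathbf R^\varepsilon=\bL^\varepsilon-c\prod_{\fp\in E_\varepsilon}\mathbf l_\fp\ \in\ \cO(Z_\varepsilon)
\]
vanishes to order greater than $i$ at the origin. For $i=0$ this is Proposition \ref{p:faces}(2).

Let $i\geqslant1$. The variables $s$ and $k_\fp$, for $\fp\in E_\varepsilon$, are part of a system of linear coordinates on $Z_\varepsilon$. So the equations $s\pm k_\fp=0$ define $2i$ distinct hyperplanes $Z_{\varepsilon'}\subset Z_\varepsilon$. By Proposition \ref{p:faces}(1) and \eqref{eq:l},
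\[
\mathbf R^\varepsilon|_{Z_{\varepsilon'}}=\cE_\fp^\pm\,\mathbf R^{\varepsilon'}+c\,\big(\cE_\fp^\pm-d\cE_\fp^\pm\big)\prod_{\fp'\in E_{\varepsilon'}}\mathbf l_{\fp'} .
\]
By the inductive hypothesis, the right side vanishes to order greater than $i$. Each homogeneous component of $\mathbf R^\varepsilon$ of degree at most $i$ is therefore divisible by $2i$ pairwise non-proportional linear forms. As $2i>i$, it is zero. This completes the induction, and the case $\varepsilon=0$ is the theorem.
\end{proof}

At $k=0$ we have $\mathbf l_\fp=\sL_\fp s$. Theorem \ref{t:leading} then gives
\[
L_p(\widetilde\pi,s)=\prod_{\fp\in E}\sL_\fp\cdot\prod_{\fp\mid p}e_\fp^*\cdot\frac{L(\pi,\frac12)}{\Omega_{\widetilde\pi}}\cdot s^r+O(s^{r+1}),
\]
which is Theorem \ref{t:main}.\qed

\end{document}
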